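\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\BS}{\mathscr{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\curl}{curl}
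\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost sure blow-up with Lie transport noise]{Almost sure blow-up for the three-dimensional\\ Euler equations with Lie transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no spatially smooth Lie transport noise regularises the three-dimensional incompressible Euler equations. For every such noise, a dense set of deterministic initial velocities in the local well-posedness class $B^1_{\infty,1}(\T^3)\subset C^1(\T^3)$ gives solutions whose gradient blows up in finite time with probability one. Nor can the noise delay blow-up uniformly over a ball of data, whatever its intensity. For the deterministic equations, the proof gives blow-up which persists under all small $C^{1,\gamma}$ perturbations, with no symmetry assumption. The argument uses the pathwise Kelvin theorem to reduce the problem to the control of a single deformation matrix by plane waves.
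\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{\bf Purpose of this paper.}
Stochastic advection by Lie transport (SALT) introduces noise into ideal fluid dynamics without disturbing Kelvin's circulation theorem \cite{Holm}. Bethencourt de Le\'on, Holm, Luesink and Takao \cite{BHLT} based this theory on the Kunita--It\^o--Wentzell (KIW) formula for $k$-forms. They expressed the expectation that the resulting equations would share the analytical properties of their deterministic counterparts. The theory of regularisation by noise suggests the opposite, namely that random stirring might destroy the coherent structures needed to form a singularity. We study this question for the SALT Euler equation on the torus $\T^3$, in the form used in \cite{CFH},
\begin{equation}\label{SALT}
\diff\omega+\Lie_u\omega\,\diff t+\sum_{i=1}^N\Lie_{\xi_i}\omega\circ\diff W^i_t=0,
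\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}
Here $\Lie_u\omega=u\cdot\nabla\omega-\omega\cdot\nabla u$, the $\xi_i$ are smooth divergence-free vector fields, and the $W^i$ are independent Brownian motions.

Let $\X$ be the Banach space of divergence-free, mean-zero vorticities in $B^0_{\infty,1}(\T^3)$. The corresponding velocities lie in $B^1_{\infty,1}\subset C^1$. This is the endpoint Besov class in which the Euler equations are locally well-posed \cite{PP,GLY}, and in two dimensions they are globally well-posed in it \cite{HK}. Each $\omega_0\in\X$ gives a unique maximal solution of \eqref{SALT}, with a lifetime $\tau>0$; see Section \ref{sec-setting}.

\begin{theorem*}[Almost sure blow-up, simplified version]
Let $\xi_1,\dots,\xi_N$ be arbitrary smooth divergence-free vector fields on $\T^3$. For a dense set of deterministic data $\omega_0\in\X$, the solution of \eqref{SALT} satisfies
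\[
\Prob\Big(\tau<\infty\ \text{ and }\ \int_0^\tau\|\nabla u(t)\|_{\infty}\,\diff t=\infty\Big)=1 .
\]
\end{theorem*}

\begin{remark}\rm
No smallness, symmetry or non-degeneracy is required of the noise. The data depend on its law, but not on its realisation. They are less regular than the data in the known deterministic examples: we do not obtain $u_0\in C^{1,\gamma}$ for any $\gamma>0$. In particular, we do not settle the question of blow-up for \eqref{SALT} in the Sobolev class of \cite{CFH}.
\end{remark}

\subsection*{Background}
Three lines of work lead to the theorem.\smallskip

\paragraph{\bf Regularisation by transport noise.}
Transport noise restores uniqueness and prevents singularities in linear transport equations, for scalars \cite{FGP}, vector fields \cite{FMN} and $k$-forms \cite{BT}. For the three-dimensional Navier--Stokes equations, suitable transport noises give global solutions with high probability \cite{FL,Agr}. Lie transport noise has the same effect under logarithmic hyperdissipation \cite{ABL}. For the Euler equations, blow-up is delayed by pseudo-transport noise \cite{JR} and prevented by certain nonlinear noises \cite{BMX}.\smallskip

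\paragraph{\bf Singularities in stochastic fluid equations.}
Crisan, Flandoli and Holm \cite{CFH} proved local well-posedness and a Beale--Kato--Majda criterion for \eqref{SALT}. Singularities are known to survive transport noise in one-dimensional models \cite{CH,ABT,AGMT}, and weak solutions of the Euler equations with transport noise are not unique \cite{HLP}. We know of no published proof of blow-up for \eqref{SALT}, apart from cases such as constant $\xi_i$ which reduce to the deterministic equation.\smallskip

\paragraph{\bf Singularities in the deterministic Euler equations.}
Elgindi \cite{Elg} constructed axisymmetric $C^{1,\gamma}$ solutions which blow up, and the range $\gamma<1/3$ has since been reached \cite{Shk,Chen,SWZZ}. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ,CM} introduced constructions with infinitely many separated scales. Blow-up from smooth data, without force or boundary, has recently been obtained in \cite{OAI,Zheng,ABC}. These results do not transfer to \eqref{SALT}. The stability theorems known to us, such as \cite{EGM,ChenHou}, concern axisymmetric perturbations, and a general noise breaks that symmetry at once. In the multiscale constructions, each scale of the datum is tuned to the future motion of the larger scales, which is now random.\smallskip

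\paragraph{\bf The main content of this paper.}$\,$
\begin{enumerate}[$\lozenge$]
\item Section \ref{sec-setting} uses the KIW formula to turn \eqref{SALT} into a pathwise problem, and states the local theory.
\item Section \ref{sec-main} states the two main theorems and sketches their proof.
\item Section \ref{sec-implications} gives their implications for stochastic and deterministic fluids.
\item Section \ref{sec-proofs} contains the proofs.
\item Section \ref{sec-conclusions} lists some questions left open.
\end{enumerate}

\section{The stochastic Euler equation along the flow of the noise}\label{sec-setting}

\subsection{Notation}
Let $\Delta_q$, $q\ge-1$, be the Littlewood--Paley blocks on $\T^3$, and put
\[
\|f\|_{B^s}=\sum_{q\ge-1}2^{sq}\|\Delta_qf\|_\infty,\qquad s=0,1 .
\]
Then $\|f\|_\infty\le\|f\|_{B^0}$ and
\begin{equation}\label{interp}
c\|f\|_{C^1}\le\|f\|_{B^1}\le C\|f\|_\infty^{1/2}\|f\|_{C^2}^{1/2}.
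\end{equation}
The space $\X$ carries the norm $\|\cdot\|_{B^0}$. It is separable, and smooth fields are dense in it. For a non-empty open set $O\subset\T^3$, let $\X_O$ be the closure in $\X$ of $\{\curl A: A\in C_c^\infty(O;\R^3)\}$. In particular $\X_{\T^3}=\X$.

Velocities and vorticities are pulled back as vector fields. Vector potentials are pulled back as one-forms, so that $\curl$ commutes with volume-preserving diffeomorphisms. For divergence-free fields $v,b$ and a one-form $A$,
\begin{equation}\label{cartan}
\Lie_vb=\curl(b\times v),\qquad \Lie_vA=(\curl A)\times v+\nabla(v\cdot A).
\end{equation}
The norm of a matrix is its operator norm, and $(\beta\otimes k)x=(k\cdot x)\beta$. For $F\in SL(3,\R)$ we shall use
\begin{equation}\label{matrix}
|F|\ge1,\qquad |F^{-1}|\le|F|^2,\qquad Fx\times Fy=F^{-T}(x\times y).
\end{equation}

\subsection{The pathwise equation}
Let $\cD$ be the set of continuous paths $(\phi_t)_{t\ge0}$ of smooth volume-preserving diffeomorphisms of $\T^3$ with $\phi_0=\mathrm{id}$. It is a Polish space under locally uniform convergence in every $C^j$. For $\phi\in\cD$ consider the equation
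\begin{equation}\label{path}
\partial_t\zeta+\Lie_v\zeta=0,\qquad v=\BS_t\zeta,\qquad\zeta(0)=\omega_0,
\qquad \BS_t:=\phi_t^*\,\curl(-\Delta)^{-1}\,(\phi_t)_* .
\end{equation}
It involves no time derivative of $\phi$. For the constant path $\phi=\mathrm{id}$ it is the deterministic Euler equation.

The flow of $\diff\phi_t=\sum_i\xi_i(\phi_t)\circ\diff W^i_t$ is a random element of $\cD$ \cite{Kunita}. The following change of variables is well known; compare \cite{DH,HLP}.

\begin{lemma}[Removal of the noise]\label{lem-KIW}
Let $\phi$ be this flow. An adapted process $\omega$ with continuous paths in $\X$, defined up to a stopping time, solves \eqref{SALT} in the sense of distributions if and only if $\zeta=\phi^*\omega$ solves \eqref{path} almost surely.
\end{lemma}

\begin{proof}
Let $\alpha$ be a smooth one-form. The pairing $\langle\alpha,\omega\rangle=\int\alpha\cdot\omega\,\diff x$ is invariant under simultaneous pull-back. The KIW formula \cite{BHLT,Kunita} gives
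\[
\diff(\phi_t^*\alpha)=\sum_i\phi_t^*\Lie_{\xi_i}\alpha\circ\diff W^i_t,
\qquad
\diff\alpha_t+\sum_i\Lie_{\xi_i}\alpha_t\circ\diff W^i_t=0\quad\text{for }\alpha_t=(\phi_t)_*\alpha .
\]
If $\zeta$ solves \eqref{path}, it is $C^1$ in time with values in $H^{-1}$, and the product rule for $\langle\alpha,\omega\rangle=\langle\phi_t^*\alpha,\zeta\rangle$ gives \eqref{SALT}. Conversely, suppose that $\omega$ solves \eqref{SALT}. After localisation, apply It\^o's product rule for the duality between $H^2$ and $H^{-2}$ to $\langle\alpha,\zeta\rangle=\langle\alpha_t,\omega\rangle$. All terms containing the $\xi_i$ cancel. What remains is $\langle\Lie_u\alpha_t,\omega\rangle\,\diff t=\langle\Lie_v\alpha,\zeta\rangle\,\diff t$.
\end{proof}

\begin{proposition}[Local theory]\label{prop-local}
For each $(\omega_0,\phi)\in\X\times\cD$, equation \eqref{path} has a unique maximal solution $\zeta\in C([0,\tau);\X)$, where $\tau=\tau(\omega_0,\phi)\in(0,\infty]$. Moreover:
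\begin{enumerate}[(i)]
\item If $\tau<\infty$, then $\int_0^\tau\|v(t)\|_{C^1}\,\diff t=\infty$.
\item For each $T$ the set $\{\tau>T\}$ is open in $\X\times\cD$. On this set, $\zeta\in C([0,T];\X)$ depends continuously on $(\omega_0,\phi)$.
\item If $(\omega_0,\phi)$ stays in a compact subset of $\{\tau>T\}$ and $\omega_0$ stays bounded in every $C^j$, then $\zeta$ stays bounded in every $C([0,T];C^j)$.
\end{enumerate}
\end{proposition}

The proof adapts the deterministic theory and is given in Section \ref{sec-prep}. Whether $\tau>T$, and the solution on $[0,T]$, depend only on $\omega_0$ and $\phi|_{[0,T]}$. Hence, for the Brownian flow, $\tau$ is a stopping time and $\omega=\phi_*\zeta$ is the unique maximal solution of \eqref{SALT}. On bounded time intervals $\|v\|_{C^1}$ is comparable to $\|\nabla u\|_\infty$, so
\begin{equation}\label{criterion}
\tau<\infty\quad\Longrightarrow\quad\int_0^\tau\|\nabla u(t)\|_\infty\,\diff t=\infty .
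\end{equation}

Let $Y_t$ be the flow of $v$. The Lagrange-to-Euler map of the fluid is $\phi_t\circ Y_t$, and its deformation matrix at the label $a$ is
\begin{equation}\label{defF}
F(t,a)=D(\phi_t\circ Y_t)(a)\in SL(3,\R).
\end{equation}
By (ii), $F(\cdot,a)\in C([0,T];SL(3,\R))$ is jointly continuous in $(a,\omega_0,\phi)$ where $\tau>T$. For smooth solutions Kelvin's theorem takes the form $\zeta(t)=(Y_t)_*\omega_0$. Thus the vorticity carried by the particle $a$ is $F(t,a)\omega_0(a)$, for every path of the noise.

\section{Blow-up for compact families and almost sure blow-up}\label{sec-main}

Fix a non-empty open set $O\subset\T^3$. The first theorem says that one small perturbation, located in $O$, causes blow-up for a whole compact family of data and noise paths.

\begin{theorem}[Simultaneous blow-up]\label{thm-compact}
For each $R>0$ there is a constant $C_R$, depending only on $R$, with the following property. Let $0<\varepsilon\le1$ and $T\ge C_R\,\varepsilon^{-10}$. Let $\cK\subset\X\times\cD$ be compact, and suppose that $\|\bar\omega\|_\infty\le R$ and $\tau(\bar\omega,\phi)>T$ for all $(\bar\omega,\phi)\in\cK$. Then there is $\omega_*\in\X_O$ with $\|\omega_*\|_{B^0}\le\varepsilon$ such that
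\[
\tau(\bar\omega+\omega_*,\phi)\le T\qquad\text{for all }(\bar\omega,\phi)\in\cK .
\]
\end{theorem}

The second theorem needs neither compactness nor any knowledge of the unperturbed solution.

\begin{theorem}[Almost sure blow-up]\label{thm-as}
Let $(\bar\omega,\phi)$ be any random element of $\X\times\cD$. The set of deterministic $\omega_*\in\X_O$ for which
\[
\Prob\big(\tau(\bar\omega+\omega_*,\phi)<\infty\big)=1
\]
is dense in $\X_O$.
\end{theorem}

The complete proofs are in Section \ref{sec-proofs}. We first describe their three ingredients.

\begin{proof}[Sketch of the proofs]
Add to the initial vorticity a wave of amplitude $w$ and direction $k\perp w$, concentrated near a label $a$. As its frequency tends to infinity, the new solution exists on any compact time interval on which the old one does. Its deformation matrix at $a$ tends to $F(I+\beta\otimes k)$, where $\beta(t)$ solves a linear ordinary differential equation. In general $\beta$ oscillates, because the wave is coupled to the ambient vorticity. By Kelvin's theorem, the single condition $k\cdot\omega_0(a)=0$ removes this coupling at all times, for every noise path.

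When the coupling is absent, the relevant component of $\beta$ is a Poisson integral in the slope of $k$. Averaging over the slope shows that some wave stretches the fluid further, however irregular the path $F(\cdot,a)$ may be. We deduce that if $\cP=\int_0^T|F|^{1/2}\diff t$ is large, then a fixed number of waves of amplitude at most $\cP^{-1/10}$ will double it. Since $\cP\ge T$ at the start, waves of small total amplitude drive $\cP$ to infinity. By continuous dependence, the limiting datum has no solution on $[0,T]$.

The correct wave depends on the noise path. For a compact family of paths, finitely many candidates suffice at each stage. We place them on disjoint balls at a common frequency, so that together they cost no more in $B^0_{\infty,1}$ than one of them does. A Baire category argument then passes from compact families to probability one.
\end{proof}

\subsection*{Relation to other approaches}
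The equation for a single wave is that of Craik and Criminale \cite{CC} and of short-wave stability theory \cite{LH,FV}. Nested waves of this kind were studied by Fabijonas and Holm \cite{FH}. The strategy of producing a singularity by repeatedly amplifying a faster oscillation is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Our use of a sequence of exact solutions with convergent data, followed by an appeal to stability at the limiting datum, is modelled on \cite{OAI}. The new elements here are the amplification lemma for an arbitrary deformation history (Lemma \ref{lem-double}), the simultaneous treatment of all noise paths, and the passage to probability one. Their price is that we have no useful bound on the frequencies, which is why the data have only endpoint regularity.

\section{Implications for stochastic and deterministic fluids}\label{sec-implications}

\paragraph{\bf Smooth Lie transport noise does not prevent blow-up.}
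Apply Theorem \ref{thm-as} to a deterministic $\bar\omega$ and the flow of the noise, and use Lemma \ref{lem-KIW} and \eqref{criterion}. This gives the following form of the theorem in the introduction.

\begin{corollary}\label{cor-SALT}
Let the $\xi_i$ be smooth and divergence-free. Let $\bar\omega\in\X$ and $\varepsilon>0$, and fix a ball in $\T^3$. There is $\omega_0\in\X$, equal to $\bar\omega$ outside the ball and with $\|\omega_0-\bar\omega\|_{B^0}<\varepsilon$, for which the solution of \eqref{SALT} almost surely has $\tau<\infty$ and $\int_0^\tau\|\nabla u\|_\infty\,\diff t=\infty$.
\end{corollary}

Theorem \ref{thm-as} uses nothing about the law of $\phi$. In the formulation \eqref{path} it therefore also covers infinitely many noise modes and non-Brownian driving signals, whenever they generate a smooth volume-preserving flow.\smallskip

\paragraph{\bf The noise does not delay blow-up uniformly.}
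Results such as \cite{FL,JR} fix a ball of data, and find a noise under which every datum in the ball survives for a long time with high probability. For \eqref{SALT} and balls of $\X$, no such noise exists.

\begin{corollary}\label{cor-delay}
There is an absolute constant $C_0$ with the following property. For any smooth divergence-free $\xi_i$ and any $\varepsilon,\eta>0$, there is $\omega_0\in\X$ with
\[
\|\omega_0\|_{B^0}\le\varepsilon,\qquad\Prob(\tau\le C_0/\varepsilon)\ge1-\eta .
\]
\end{corollary}

\begin{proof}
Put $\phi'_t=\phi_{t/\varepsilon}$. Rescaling time in \eqref{path} gives $\tau(\varepsilon\omega_*,\phi)=\varepsilon^{-1}\tau(\omega_*,\phi')$. Choose a compact set $P\subset\cD$ with $\Prob(\phi'\in P)\ge1-\eta$. The zero solution is global for every path. Hence Theorem \ref{thm-compact}, with $R=1$ and perturbation size $1$, applies to $\{0\}\times P$. Take $\omega_0=\varepsilon\omega_*$.
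\end{proof}

Without noise, every datum of norm at most $\varepsilon$ survives for a time $c/\varepsilon$, by the proof of Proposition \ref{prop-local}. The noise therefore cannot improve the worst-case lifetime by more than an absolute factor.\smallskip

\paragraph{\bf Stable blow-up without symmetry.}
The theorems also give information when $\phi=\mathrm{id}$.

\begin{corollary}\label{cor-det}
Consider the deterministic Euler equations on $\T^3$.
\begin{enumerate}[(i)]
\item There is $\omega_*\in\X$ with the following property. For every $\gamma\in(0,1)$ there is $r_\gamma>0$ such that the solution with datum $\omega_*+\bar\omega$ blows up by time $C_0$ whenever $\bar\omega\in\X$ and $\|\bar\omega\|_{C^\gamma}\le r_\gamma$.
\item Every Gaussian measure on $\X$ has an arbitrarily small translate under which almost every datum blows up in finite time.
\end{enumerate}
\end{corollary}

\begin{proof}
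The set $\{\bar\omega\in\X:\|\Delta_q\bar\omega\|_\infty\le r(q+2)^{-2}\text{ for all }q\}$ is compact in $\X$, and it contains a ball of $\X\cap C^\gamma$ for every $\gamma$. For small $r$ we have $\|\bar\omega\|_\infty\le1$ and $\tau>C_0$ on it, by Proposition \ref{prop-local}(ii) at the zero datum. Theorem \ref{thm-compact} gives (i). Part (ii) is a special case of Theorem \ref{thm-as}.
\end{proof}

\section{Proof of the blow-up theorems}\label{sec-proofs}

\subsection{Preparatory estimates}\label{sec-prep}
In this subsection and in Section \ref{sec-waves}, time ranges over a bounded interval and $\phi$ over a compact subset of $\cD$. Constants may depend on both.

The operator $\BS_t$ is the conjugate of a Fourier multiplier by a smooth diffeomorphism. It is therefore a pseudodifferential operator of order $-1$, with uniform symbol bounds. We use the following standard consequences \cite{Taylor,Stein}. The operator $\BS_t$ gains one derivative in the Besov scale and in $W^{s,p}$, $1<p<\infty$. The kernel $\kappa_r$ of $\BS_t\Delta_r$ satisfies
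\begin{equation}\label{kernel}
|\nabla_x^j\kappa_r(x,y)|\le C_j\,2^{(2+j)r}\big(1+2^r\dist(x,y)\big)^{-5}.
\end{equation}
Finally, for every $n$,
\begin{equation}\label{almost-diag}
2^q\|\Delta_q\BS_tb\|_\infty\le C_n\sum_r2^{-n|q-r|}\|\Delta_rb\|_\infty .
\end{equation}

\begin{lemma}[Commutators]\label{lem-comm}
There is an absolute constant $q_0$ such that, for divergence-free $v\in B^1_{\infty,1}$ and $b\in B^0_{\infty,1}$,
\begin{equation}\label{comm1}
\|\Delta_q\Lie_vb-v\cdot\nabla\Delta_qb\|_\infty\le C\|v\|_{C^1}\sum_{r\ge q-q_0}2^{q-r}\|\Delta_rb\|_\infty+C\|b\|_\infty\sum_{|r-q|\le q_0}2^r\|\Delta_rv\|_\infty .
\end{equation}
For smooth divergence-free $h$ and $b$,
\begin{equation}\label{comm2}
\|h\cdot\nabla\BS_tb-\BS_t\Lie_hb\|_{B^1}\le C\|h\|_{B^1}\|b\|_{B^0}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f_r=\Delta_rf$ and $f_{<r}=\sum_{r'<r-5}f_{r'}$. For \eqref{comm1} we use Bony's decomposition. The terms in which $v$ has the lower frequency contribute
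\[
\sum_{|r-q|\le q_0}\Big([\Delta_q,v_{<r}\cdot\nabla]b_r+(v_{<r}-v)\cdot\nabla\Delta_qb_r-\Delta_q(b_r\cdot\nabla v_{<r})\Big),
\]
and each summand is bounded by $C\|v\|_{C^1}\|b_r\|_\infty$. The terms $\Delta_q\Lie_{v_r}b_{<r}$ vanish unless $|r-q|\le q_0$, and are bounded by $C2^r\|v_r\|_\infty\|b\|_\infty$. The remaining terms are $\Delta_q\curl(b_r\times v_{r'})$ with $|r-r'|\le5$. They vanish unless $r\ge q-q_0$, and are bounded by $C2^{q-r}\|v\|_{C^1}\|b_r\|_\infty$.

For \eqref{comm2}, first let $r'\ge r-5$. The operator $\BS_t\curl$ has order zero, so \eqref{interp} and \eqref{kernel} give
\[
\|h_{r'}\cdot\nabla\BS_tb_r\|_{B^1}+\|\BS_t\curl(b_r\times h_{r'})\|_{B^1}\le C2^{r'}\|h_{r'}\|_\infty\|b_r\|_\infty .
\]
These bounds sum to the right side of \eqref{comm2}. The remaining terms, with $g=h_{<r}$, are
\[
\BS_t(b_r\cdot\nabla g)+\sum_ig^i[\partial_i,\BS_t]b_r+\sum_i[g^i,\BS_t]\partial_ib_r .
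\]
Here $[\partial_i,\BS_t]$ has order $-1$, and the operators act only on functions of frequency comparable to $2^r$. In the last sum the kernel is multiplied by $g^i(x)-g^i(y)$. Since $\|\nabla^2g\|_\infty\le C2^r\|h\|_{C^1}$, estimate \eqref{kernel} bounds the $C^j$ norm of each term by $C2^{(j-1)r}\|h\|_{C^1}\|b_r\|_\infty$ for $j\le2$. Apply \eqref{interp} and sum in $r$.
\end{proof}

Suppose that $\partial_tb+\Lie_vb=f$, with $v$ and $b$ divergence-free. Integrating the equation for $\Delta_qb$ along the flow of $v$ and summing \eqref{comm1} gives the case $s=0$ of
\begin{equation}\label{linear}
\|b(t)\|_{B^s}\le\|b(0)\|_{B^s}+\int_0^t\big(C\|v\|_{B^1}\|b\|_{B^s}+\|f\|_{B^s}\big)\,\diff t' .
\end{equation}
With $s=1$, the same inequality holds for the equation $\partial_tb+v\cdot\nabla b=f$; see \cite[Theorem 3.14]{BCD}.

\begin{proof}[Proof of Proposition \ref{prop-local}]
We use the method of frequency envelopes. Let $(m_q)$ be a positive non-decreasing sequence with $m_{q+1}/m_q$ bounded, and put $\|\zeta\|_m=\sum_qm_q\|\Delta_q\zeta\|_\infty$. For a solution of \eqref{path} we have $\|\zeta\|_\infty\le C\|v\|_{C^1}\le C'\|\zeta\|_{B^0}$. Thus \eqref{comm1}, \eqref{almost-diag} and Gronwall's lemma give
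\begin{equation}\label{tame}
\|\zeta(t)\|_m\le\|\omega_0\|_m\exp\Big(C\int_0^t\|v\|_{C^1}\,\diff t'\Big).
\end{equation}
The constant depends on $m$ only through the bound on the ratios. For unbounded $m$, the estimate is justified by first truncating $m$. The choice $m_q=1$ bounds $\|\zeta\|_{B^0}$ by $2\|\omega_0\|_{B^0}$ up to time $c/\|\omega_0\|_{B^0}$. The choices $m_q=2^{jq}$ propagate smoothness.

Let $\zeta,\zeta'$ be solutions for the paths $\phi,\phi'$, and put $A=\curl(-\Delta)^{-1}(\zeta-\zeta')$. By \eqref{cartan}, the one-form $\partial_tA+\Lie_vA+\zeta'\times(v-v')$ is closed, and hence orthogonal to $A$. Since $v-v'=\BS_t\curl A+(\BS_t-\BS_t')\zeta'$, we obtain
\begin{equation}\label{weak}
\frac{\diff}{\diff t}\|A\|_{L^2}\le C\big(\|v\|_{C^1}+\|\zeta'\|_\infty\big)\big(\|A\|_{L^2}+\|(\BS_t-\BS'_t)\zeta'\|_{L^2}\big).
\end{equation}
This proves uniqueness.

For smooth data, the usual iteration $\partial_t\zeta^{n+1}+\Lie_{\BS_t\zeta^n}\zeta^{n+1}=0$ in H\"older spaces gives a local solution, and \eqref{tame} continues it up to time $c/\|\omega_0\|_{B^0}$. A convergent sequence of data in $\X$ is bounded in $\|\cdot\|_m$ for some weight with $m_q\to\infty$ and $m_{q+1}\le2m_q$. On the common interval of existence, \eqref{tame} makes the high frequencies of the solutions uniformly small, and \eqref{weak} makes the low frequencies converge. The solutions therefore converge in $\X$, uniformly in time. This gives existence for all data, and (i) and (iii) then follow from \eqref{tame}, once (ii) is known.

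The same convergence argument applies when the paths also converge. Indeed, take $\zeta'$ to be the limiting solution; then the last term in \eqref{weak} tends to zero uniformly in time. If this solution is bounded by $M$ on $[0,T]$, repeat the argument on finitely many intervals of length $c/(M+1)$. This proves (ii).
\end{proof}

The continuity in Proposition \ref{prop-local}(ii) is not uniform on bounded sets of data. For the deformation matrix, however, there is a uniform estimate.

\begin{lemma}[Uniform Lagrangian stability]\label{lem-stab}
Given $M$, $T$ and a compact set of paths, there are $r_0,C>0$ with the following property. Let $\omega_0$ be smooth, with $\tau(\omega_0,\phi)>T$ and $\|\zeta\|_{B^0}\le M$ on $[0,T]$. If $\vartheta\in\X$ and $\|\vartheta\|_{B^0}\le r_0$, then $\tau(\omega_0+\vartheta,\phi)>T$, and the two deformation matrices differ by at most $C\|\vartheta\|_{B^0}$ on $[0,T]\times\T^3$.
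\end{lemma}

\begin{proof}
First let $\vartheta$ be smooth, and consider the data $\omega_0+s\vartheta$, $0\le s\le1$. We work on the largest interval of $s$, starting at $0$, on which the solutions exist on $[0,T]$ with norm at most $2M+1$. This interval is closed, by Proposition \ref{prop-local}(i) and (ii). On it the solutions are smooth in $x$, and differentiable in $s$ by the usual difference quotient argument.

Define the divergence-free fields $h=(\partial_sY)\circ Y^{-1}$ and $b=Y_*\vartheta$. Differentiating $\zeta=Y_*(\omega_0+s\vartheta)$ gives
\begin{equation}\label{s-eq}
\partial_s\zeta+\Lie_h\zeta=b .
\end{equation}
Equality of the mixed derivatives of $Y$ gives $\partial_th+v\cdot\nabla h=\partial_sv+h\cdot\nabla v$. Hence
\[
\partial_th+v\cdot\nabla h=\big(h\cdot\nabla\BS_t\zeta-\BS_t\Lie_h\zeta\big)+\BS_tb,\qquad h|_{t=0}=0 .
\]
Since $\partial_tb+\Lie_vb=0$, estimate \eqref{linear} yields $\|b\|_{B^0}\le C\|\vartheta\|_{B^0}$. Then \eqref{comm2} and \eqref{linear} yield $\|h\|_{B^1}\le C\|\vartheta\|_{B^0}$. Now apply \eqref{linear} to \eqref{s-eq}, treating the parameter $s$ as time:
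\[
\|\zeta\|_{B^0}\le\big(M+C\|\vartheta\|_{B^0}\big)\exp\big(C\|\vartheta\|_{B^0}\big).
\]
For small $r_0$ this is less than $2M+1$, so the interval is all of $[0,1]$. The identities $\partial_sY=h(Y)$ and $\partial_sDY=Dh(Y)DY$ give the estimate for $F$. A general $\vartheta$ is treated by smooth approximation, using the bound $2M+1$ and Proposition \ref{prop-local}(i) and (ii).
\end{proof}

\subsection{Stretching by plane waves}\label{sec-control}
This subsection concerns ordinary differential equations only. Its constants do not depend on $T$.

\begin{definition}\rm
A \emph{state} is a pair $(F,\Omega)$ in $\cZ_T=C([0,T];SL(3,\R))\times\R^3$, a space which we equip with the uniform distance. The \emph{potential} of the state is
\[
\cP(F,\Omega)=\int_0^T|F(t)|^{1/2}\,\diff t\ \ge\ T .
\]
Given $k\ne0$ and $w\perp k$, put $G=F^TF$ and solve the linear equation
\begin{equation}\label{beta}
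\dot\beta=\frac{\big[G\big(w+(k\cdot\Omega)\beta\big)\big]\times k}{|F^{-T}k|^2},\qquad\beta(0)=0 .
\end{equation}
The \emph{move} $\cT_{k,w}$, of \emph{size} $|w|$, is the map
\[
\cT_{k,w}(F,\Omega)=\big(F(I+\beta\otimes k),\ \Omega+w\big).
\]
\end{definition}

Since $k\cdot\beta=0$, each move maps $\cZ_T$ continuously to itself. It does not depend on the length of $k$, and a move of size zero is the identity. Below, $|E|$ denotes the Lebesgue measure of a set of times.

\begin{lemma}[One move]\label{lem-move}
Let $e,\nu$ be orthogonal unit vectors, and let $(F,\Omega)$ be a state with $\Omega$ parallel to $e$. Suppose that $|F|\le K$ and $|Fe|\ge\rho>0$ on a set $E\subset[0,T]$ of positive measure, where $K\ge2$. For every $\delta>0$ there is $k\perp e$ such that the state $(F_+,\Omega_+)=\cT_{k,\delta e}(F,\Omega)$ satisfies $F_+e=Fe$, and
\[
|F_+^{-T}\nu|\ge\Big(\frac{c\,\delta\rho|E|}{\log K}-1\Big)|F^{-T}\nu|
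\]
on a subset of $E$ of measure at least $|E|/4$. The constant $c>0$ is absolute.
\end{lemma}

\begin{proof}
Put $k_0=\nu\times e$, so that $k_0\times\nu=e$. We consider $k=k_0+s\nu$ with $s\in\R$. Then $k\cdot e=0$, and so $F_+e=Fe$ and $k\cdot\Omega=0$.

Let $n=F^{-T}\nu$. Completing the square and using \eqref{matrix}, we find a continuous function $\mu(t)$ with values in the upper half-plane such that
\[
|F^{-T}k|=|n|\,|s-\mu|,\qquad|\mu|=\frac{|F^{-T}k_0|}{|n|},\qquad\operatorname{Im}\mu=\frac{|F^{-T}k_0\times n|}{|n|^2}=\frac{|Fe|}{|n|^2}.
\]
On $E$ we have $K^{-1}\le|n|\le K^2$ and $|Fe|\ge K^{-2}$. Therefore $|\mu|\le K^3$ and $\operatorname{Im}\mu\ge K^{-6}$ there.

Since $(Ge\times k)\cdot\nu=Ge\cdot(k\times\nu)=|Fe|^2$, equation \eqref{beta} gives
\begin{equation}\label{poisson}
\beta(t)\cdot\nu=\delta\int_0^t|Fe|\,\frac{\operatorname{Im}\mu}{|s-\mu|^2}\,\diff t',
\qquad
F_+^{-T}\nu=n-(\beta\cdot\nu)F^{-T}k .
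\end{equation}
The integrand is non-negative, so times outside $E$ can only increase $\beta\cdot\nu$. Split $E$ into an earlier part $E'$ and a later part $E''$ of equal measure, and set
\[
I(s)=\int_{E'}\frac{\operatorname{Im}\mu}{|s-\mu|^2}\,\diff t,\qquad J(s)=\frac1{|E''|}\int_{E''}\frac{\diff t}{|s-\mu|}.
\]
For $t\in E$,\[
\int_{|s|\le2K^3}\frac{\operatorname{Im}\mu}{|s-\mu|^2}\,\diff s\ge\frac\pi2,
\qquad
\int_{|s|\le2K^3}\frac{\diff s}{|s-\mu|}\le C\log K .
\]
By Fubini's theorem there is an $s$ with $I(s)\ge2c\,|E|\,J(s)/\log K$, where $c$ is absolute. By Chebyshev's inequality, $|s-\mu(t)|\ge1/(2J(s))$ on at least half of $E''$. At those times \eqref{poisson} gives
\[
(\beta\cdot\nu)\,|F^{-T}k|\ge\delta\rho\,I(s)\,|s-\mu|\,|n|\ge\frac{c\,\delta\rho|E|}{\log K}\,|n| .
\]
The triangle inequality completes the proof.
\end{proof}

\begin{lemma}[Doubling the potential]\label{lem-double}
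For each $R$ there is $p_0(R)\ge2$ with the following property. Let $(F,\Omega)$ be a state with $|\Omega|\le R$ and potential $\cP\ge p_0(R)$. Then some sequence of $38$ moves, each of size at most $\cP^{-1/10}$, leads to a state of potential at least $2\cP$.
\end{lemma}

\begin{proof}
Partition $[0,T]$ into the sets $\{L\le|F|<2L\}$, with $L=1,2,4,\dots$. Since $\sum_LL^{-1/6}<\infty$, one of these sets, $E$, satisfies $|E|\ge c\,\cP L^{-2/3}$. Define
\[
S=\cP L^{1/3}\ge\cP,\qquad\delta=S^{-1/10},\qquad K=S^6 .
\]
Because $L\le S^3$, we have
\begin{equation}\label{Esize}
L|E|\ge cS,\qquad|E|\ge c\,\cP S^{-2}.
\end{equation}
Moves of size zero are allowed, so it suffices to use at most $38$ moves. Suppose for contradiction that every state $(F',\Omega')$ reached in at most $38$ moves of size at most $\delta$ has potential less than $2\cP$. For each such state, Chebyshev's inequality gives
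\begin{equation}\label{badset}
\big|\{t:|F'(t)|>K\}\big|\le2\cP S^{-3}\le C|E|/S .
\end{equation}

The first move turns the vorticity towards a stretched direction. At each $t\in E$, one of the six vectors $w=\pm\delta e_1,\pm\delta e_2,\pm\delta e_3$ satisfies $|F(t)(\Omega+w)|\ge\delta L/2$. Fix a $w$ which does so on a subset of measure at least $|E|/6$. Choose $k$ orthogonal to both $\Omega$ and $w$, and put
\[
(F_0,\Omega_0)=\cT_{k,w}(F,\Omega),\qquad e=\Omega_0/|\Omega_0|,\qquad\rho=\frac{\delta L}{2(R+1)} .
\]
Since $k\cdot e=0$, we have $|F_0e|=|Fe|\ge\rho$ on that subset.

Fix a unit vector $\nu\perp e$. For $0\le j\le37$ we construct a state $(F_j,\Omega_j)$, reached in $j+1$ moves, and a set $E_j$ with $|E_j|\ge8^{-j}|E|/12$. They will have $\Omega_j$ parallel to $e$, and
\begin{equation}\label{induct}
|F_j|\le K,\qquad|F_je|\ge\rho,\qquad|F_j^{-T}\nu|\ge K^{-1}S^{j/2}\qquad\text{on }E_j .
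\end{equation}
For $j=0$, remove the set in \eqref{badset} from the subset above. The third inequality then follows from the first.

To pass from $j$ to $j+1$, apply Lemma \ref{lem-move} on $E_j$. By \eqref{Esize}, the factor gained is at least
\[
\frac{c'\delta^2L|E|}{(R+1)\log S}-1\ \ge\ \frac{c''S^{4/5}}{(R+1)\log S}-1\ \ge\ S^{1/2},
\]
provided $p_0(R)$ is large. It is gained on a set of measure at least $|E_j|/4$. For large $p_0(R)$, removing the set \eqref{badset} for the new state leaves a set $E_{j+1}$ of measure at least $|E_j|/8$.

For $j=37$, \eqref{induct} gives $|F_{37}^{-T}\nu|\ge S^{25/2}$ on a non-empty set. On the same set $|F_{37}^{-1}|\le|F_{37}|^2\le S^{12}$. This is a contradiction.
\end{proof}

\subsection{Realising moves by solutions of the Euler equation}\label{sec-waves}
When $\tau(\omega_0,\phi)>T$, the state of the particle $a$ is
\[
z(a;\omega_0,\phi)=\big(F(\cdot,a),\,\omega_0(a)\big)\in\cZ_T .
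\]
It is continuous in all three arguments.

Take finitely many distinct points $a_l\in O$, unit vectors $k_l$, and vectors $w_l\perp k_l$ with $|w_l|\le\delta$. Choose smooth cut-offs $0\le\chi_l\le1$, equal to one near $a_l$ and supported in small disjoint balls contained in $O$. On these balls put $\theta_l(a)=k_l\cdot(a-a_l)$, and define
\begin{equation}\label{packet}
\vartheta_\lambda=\curl\Big(\frac1\lambda\sum_l\chi_l\sin(\lambda\theta_l)\,w_l\times k_l\Big)\in\X_O .
\end{equation}
Then $\vartheta_\lambda(a_l)=w_l$. The supports are disjoint, so the vector potential in \eqref{packet} is bounded by $\delta/\lambda$, and its $C^2$ norm is at most $C\delta\lambda+O(1)$. Thus \eqref{interp} gives
\begin{equation}\label{cost}
\|\vartheta_\lambda\|_{B^0}\le C_*\delta\qquad\text{for all large }\lambda .
\end{equation}
The constant $C_*$ is absolute. In particular, it does not depend on the number of waves.

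\begin{proposition}[Wave packets]\label{prop-waves}
Let $\cK\subset\X\times\cD$ be compact, with $\tau>T$ on $\cK$. For large $\lambda$ we have $\tau(\omega_0+\vartheta_\lambda,\phi)>T$ for all $(\omega_0,\phi)\in\cK$. For each $l$,
\[
z(a_l;\omega_0+\vartheta_\lambda,\phi)\longrightarrow\cT_{k_l,w_l}\,z(a_l;\omega_0,\phi)\qquad\text{as }\lambda\to\infty,
\]
uniformly on $\cK$.
\end{proposition}

\begin{proof}
In Steps 1--3 we assume that the data in $\cK$ are bounded in every $C^j$. By Proposition \ref{prop-local}(iii), so are the corresponding $\zeta$, $v$ and $Y$. We write $\mathcal O(\lambda^{-s})$ for a field whose $C^j$ norm is at most $C_j\lambda^{j-s}$ for every $j$, uniformly on $[0,T]\times\cK$.\smallskip

{\bf Step 1: an approximate solution.}
For each label $a$, let $\beta_l(t,a)$ solve \eqref{beta} for the state $z(a;\omega_0,\phi)$, with $k=k_l$ and $w=\chi_l(a)w_l$. Define a one-form $p_l$, and then a phase, a vector field and a one-form in Eulerian coordinates, by
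\[
p_l=\chi_l\,w_l\times k_l-\omega_0\times\beta_l,\qquad
\Theta_l=\theta_l\circ Y_t^{-1},\qquad b_l=(Y_t)_*\dot\beta_l,\qquad m_l=(Y_t)_*p_l .
\]
For different $l$, the amplitudes have disjoint supports. Kelvin's theorem $\zeta=Y_*\omega_0$ and \eqref{matrix} give
\begin{equation}\label{amplitude}
(\partial_t+v\cdot\nabla)\Theta_l=0,\qquad b_l\cdot\nabla\Theta_l=0,\qquad(\partial_t+\Lie_v)m_l+\zeta\times b_l=0 .
\end{equation}
Set $A=\lambda^{-1}\sum_l\sin(\lambda\Theta_l)m_l$ and $V=\BS_t\curl A$. We claim that
\begin{equation}\label{Vexp}
V=\frac1\lambda\sum_l\sin(\lambda\Theta_l)\,b_l+\mathcal O(\lambda^{-2}).
\end{equation}

Indeed, $\BS_t\curl=\phi_t^*\,\Pi\,(\phi_t)_*$, where $\Pi=\curl(-\Delta)^{-1}\curl$. Let $\Theta$ be a smooth real phase with no critical point on the support of a smooth field $m$. The expansion of a pseudodifferential operator on an oscillatory function \cite[Chapter VIII]{Taylor} reads
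\[
\Pi\big(e^{i\lambda\Theta}m\big)=e^{i\lambda\Theta}\,\frac{(\nabla\Theta\times m)\times\nabla\Theta}{|\nabla\Theta|^2}+\mathcal O(\lambda^{-1}).
\]
After push-forward by $\phi_t$, our phase gradient is $F^{-T}k_l$ and our amplitude is $F^{-T}p_l$. By \eqref{matrix}, the leading coefficient pulled back to the labels is
\[
\frac{F^{-1}\big(F(k_l\times p_l)\times F^{-T}k_l\big)}{|F^{-T}k_l|^2}=\frac{[G(k_l\times p_l)]\times k_l}{|F^{-T}k_l|^2}.
\]
Since $k_l\times p_l=\chi_lw_l+(k_l\cdot\omega_0)\beta_l$, this equals $\dot\beta_l$. This proves \eqref{Vexp}.

Put $\zeta^{\rm ap}=\zeta+\curl A$ and $v^{\rm ap}=v+V$. By \eqref{cartan},
\[
\partial_t\zeta^{\rm ap}+\Lie_{v^{\rm ap}}\zeta^{\rm ap}=\curl\big((\partial_t+\Lie_v)A+\zeta\times V+(\curl A)\times V\big).
\]
The first two terms inside the curl add up to $\mathcal O(\lambda^{-2})$, by \eqref{amplitude} and \eqref{Vexp}. For the third we use $b_l\cdot\nabla\Theta_l=0$:
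\begin{align*}
(\curl A)\times V&=-\frac1\lambda\sum_l\sin(\lambda\Theta_l)\cos(\lambda\Theta_l)\,(m_l\cdot b_l)\nabla\Theta_l+\mathcal O(\lambda^{-2})\\
&=-\frac1{2\lambda^2}\nabla\sum_l\sin^2(\lambda\Theta_l)\,(m_l\cdot b_l)+\mathcal O(\lambda^{-2}).
\end{align*}
The gradient has zero curl, and therefore
\begin{equation}\label{residual}
\partial_t\zeta^{\rm ap}+\Lie_{v^{\rm ap}}\zeta^{\rm ap}=\curl\mathcal R,\qquad\mathcal R=\mathcal O(\lambda^{-2}).
\end{equation}
Moreover $\zeta^{\rm ap}(0)=\omega_0+\vartheta_\lambda$, and both $\zeta^{\rm ap}$ and $\nabla v^{\rm ap}$ are $\mathcal O(1)$.\smallskip

{\bf Step 2: the exact solution.}
Write the exact solution with this datum as $\zeta^\lambda=\zeta^{\rm ap}+\zeta^\sharp$, with velocity $v^\lambda=v^{\rm ap}+v^\sharp$. Then
\[
(\partial_t+\Lie_{v^\lambda})\zeta^\sharp+\Lie_{v^\sharp}\zeta^{\rm ap}=-\curl\mathcal R,\qquad\zeta^\sharp(0)=0 .
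\]
Hence $\zeta^\sharp=\curl A^\sharp$, where $A^\sharp$ solves
\[
(\partial_t+\Lie_{v^\lambda})A^\sharp+\zeta^{\rm ap}\times v^\sharp=-\mathcal R,\qquad A^\sharp(0)=0 .
\]
Define
\[
\mathcal N=\lambda\|A^\sharp\|_{L^6}+\|\zeta^\sharp\|_{L^6}+\lambda^{-1}\|\nabla\zeta^\sharp\|_{L^6}.
\]
The mapping properties of $\BS_t$ give $\|v^\sharp\|_{W^{j,6}}\le C\lambda^{j-1}\mathcal N$ for $j=0,1,2$.

As long as $\|\zeta^\sharp\|_{B^0}\le1$, both $\nabla v^\lambda$ and $\zeta^\sharp$ are bounded independently of $\lambda$. We estimate the equations for $A^\sharp$, $\zeta^\sharp$ and $\nabla\zeta^\sharp$ in $L^6$. The terms which involve higher derivatives of the coefficients satisfy
\begin{gather*}
\|\nabla^j\Lie_{v^\sharp}\zeta^{\rm ap}\|_{L^6}\le C\lambda^j\mathcal N\qquad(j=0,1),\\
\big\||\zeta^\sharp|\,|\nabla^2v^\lambda|\big\|_{L^6}\le C\lambda\|\zeta^\sharp\|_{L^6}+C\|v^\sharp\|_{W^{2,6}}\le C\lambda\mathcal N .
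\end{gather*}
With \eqref{residual} we obtain $\dot{\mathcal N}\le C\mathcal N+C\lambda^{-1}$, and so $\mathcal N\le C\lambda^{-1}$. Bernstein's inequality gives $\|f\|_{B^0}\le C\|f\|_{L^6}^{1/2}\|f\|_{W^{1,6}}^{1/2}$. Consequently
\begin{equation}\label{error}
\|\zeta^\sharp\|_{B^0}+\|\nabla v^\sharp\|_\infty\le C\lambda^{-1/2},\qquad\|v^\sharp\|_\infty\le C\lambda^{-3/2}.
\end{equation}
For large $\lambda$ this improves the assumed bound. Thus the exact solution exists on $[0,T]$ and satisfies \eqref{error} there.\smallskip

{\bf Step 3: the deformation matrix.}
Consider the map
\[
Z_t(a)=Y_t\Big(a+\frac1\lambda\sum_l\sin(\lambda\theta_l(a))\,\beta_l(t,a)\Big).
\]
Its derivative is bounded. Since $k_l\cdot\beta_l=0$, we have $\Theta_l(t,Z_t(a))=\theta_l(a)$ on the $l$th ball for large $\lambda$. By \eqref{Vexp} and \eqref{error}, the defect $\partial_tZ-v^\lambda(Z)$ is therefore at most $C\lambda^{-3/2}$, and its derivative in $a$ is at most $C\lambda^{-1/2}$.

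Let $Y^\lambda$ be the flow of $v^\lambda$. Gronwall's lemma first gives $|Y^\lambda-Z|\le C\lambda^{-3/2}$. It follows that
\[
|Dv^\lambda(Y^\lambda)-Dv^\lambda(Z)|\le C\lambda|Y^\lambda-Z|+2\|Dv^\sharp\|_\infty\le C\lambda^{-1/2}.
\]
A second application gives $|DY^\lambda-DZ|\le C\lambda^{-1/2}$. At the point $a_l$ we have $Z_t=Y_t$ and $DZ_t=DY_t\,(I+\beta_l\otimes k_l)$. Together with \eqref{defF} and $\vartheta_\lambda(a_l)=w_l$, this proves the proposition for smooth data.\smallskip

{\bf Step 4: general data.}
Let $\cK_n$ be obtained from $\cK$ by replacing each $\omega_0$ with $\omega_0^n=\sum_{q\le n}\Delta_q\omega_0$. By compactness, $\omega_0^n\to\omega_0$ in $\X$, uniformly on $\cK$. For large $n_0$, the union of $\cK$ and all $\cK_n$ with $n\ge n_0$ is thus a compact subset of $\{\tau>T\}$. Steps 1--3 apply to each such $\cK_n$.

On this union, $\|\zeta\|_{B^0}$, $|DY|$ and $|F|$ are bounded. By \eqref{beta}, the quantities $|m_l|$ and $|\nabla\Theta_l|$ are then bounded independently of $n$. Hence
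\[
\|A\|_\infty\le C/\lambda,\qquad\|A\|_{C^2}\le C\lambda+C(n),
\]
with $C$ independent of $n$. By \eqref{interp} and \eqref{error}, there is an $M$ \emph{independent of $n$} which bounds in $\X$, on $[0,T]$, the solutions with data $\omega_0^n+\vartheta_\lambda$, for all $\lambda\ge\lambda(n)$.

Apply Lemma \ref{lem-stab} to these solutions, with perturbation $\omega_0-\omega_0^n$. For large $n$ and $\lambda\ge\lambda(n)$, it gives $\tau(\omega_0+\vartheta_\lambda,\phi)>T$ and
\[
\dist\big(z(a_l;\omega_0+\vartheta_\lambda,\phi),\,z(a_l;\omega^n_0+\vartheta_\lambda,\phi)\big)\le C\|\omega_0-\omega_0^n\|_{B^0}.
\]
Let $\lambda\to\infty$, and then $n\to\infty$. The continuity of $z$ and of the moves completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm-compact} and \ref{thm-as}}
For $p=(\bar\omega,\phi)\in\X\times\cD$ and $\omega\in\X_O$, we abbreviate
\[
\tau(\omega;p)=\tau(\bar\omega+\omega,\phi),\qquad z(a;\omega;p)=z(a;\bar\omega+\omega,\phi).
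\]
A \emph{list} $\Lambda$ is a finite collection of pairs $(\cK,T)$, with $\cK\subset\X\times\cD$ compact and $T>0$. Let $\cA_i(\Lambda)$ be the set of $\omega\in\X_O$ such that, for every $(\cK,T)\in\Lambda$ and every $p\in\cK$,
\[
\tau(\omega;p)>T\qquad\text{and}\qquad\cP\big(z(a;\omega;p)\big)>2^i\ \text{ for some }a\in O .
\]
The potential is computed on $[0,T]$, and the label $a$ may depend on $p$. These sets decrease as $i$ increases or as the list grows. Define the closed set
\[
\cC(\Lambda)=\bigcap_{i\ge0}\overline{\cA_i(\Lambda)} .
\]
Its elements cause blow-up:
\begin{equation}\label{closed}
\omega\in\cC(\Lambda),\quad(\cK,T)\in\Lambda,\quad p\in\cK\qquad\Longrightarrow\qquad\tau(\omega;p)\le T .
\end{equation}
Indeed, if $\tau(\omega;p)>T$, then Proposition \ref{prop-local}(ii) bounds $F$ on $[0,T]\times\T^3$, uniformly in a neighbourhood of $\omega$. That neighbourhood would miss $\cA_i(\Lambda)$ for large $i$.\smallskip

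{\bf Step 1: from one level to the next.}
Let $\omega\in\cA_i(\Lambda)$. Suppose that $\|\bar\omega+\omega\|_\infty\le R$ for all $\bar\omega$ occurring in $\Lambda$, and that $2^i\ge p_0(R)$. Put $\delta=2^{-i/10}$. We claim that there is $\omega'\in\cA_{i+1}(\Lambda)$ with
\begin{equation}\label{round}
\|\omega'-\omega\|_{B^0}\le38\,C_*\delta .
\end{equation}

For each $T$, let $U_0\subset\cZ_T$ be the set of states of potential greater than $2^{i+1}$. Let $U_{j+1}$ be the set of states which some move of size at most $\delta$ sends into $U_j$. All these sets are open. Say that $\omega$ \emph{has rank $j$} if, for every $(\cK,T)\in\Lambda$ and $p\in\cK$, we have $\tau(\omega;p)>T$ and $z(a;\omega;p)\in U_j$ for some $a\in O$. By Lemma \ref{lem-double}, our $\omega$ has rank $38$. Having rank $0$ means belonging to $\cA_{i+1}(\Lambda)$. It therefore suffices to lower the rank by one with a perturbation of norm at most $C_*\delta$.

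Let $\omega$ have rank $j+1$. For each $(\cK,T)\in\Lambda$ and $p\in\cK$, choose $a\in O$ and a move of size at most $\delta$ with $\cT_{k,w}\,z(a;\omega;p)\in U_j$. By continuity, the state $\cT_{k,w}\,z(a';\omega;p')$ stays a fixed positive distance from the complement of $U_j$ for all $a'$ near $a$ and all $p'$ near $p$. Finitely many of these neighbourhoods cover each $\cK$.

We thus obtain finitely many triples $(a_l,k_l,w_l)$ and a number $\eta>0$ with the following property. For every $(\cK,T)\in\Lambda$ and $p\in\cK$, there is an $l$ such that the $\eta$-ball about $\cT_{k_l,w_l}\,z(a_l;\omega;p)$ lies in $U_j$. Since each label may be moved slightly, we can take the $a_l$ to be distinct. Form the packet \eqref{packet} from all these triples. Proposition \ref{prop-waves}, applied to each pair in the list, shows that $\omega+\vartheta_\lambda$ has rank $j$ for large $\lambda$. With \eqref{cost}, this proves \eqref{round}.\smallskip

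{\bf Step 2: iteration.}
There are an absolute constant $C_\dagger$ and an integer $i_0(R)$ such that
\begin{equation}\label{distance}
\omega\in\cA_i(\Lambda),\quad i\ge i_0(R)\quad\Longrightarrow\quad\|\omega_*-\omega\|_{B^0}\le C_\dagger2^{-i/10}\ \text{ for some }\omega_*\in\cC(\Lambda),
\end{equation}
whenever $\|\bar\omega+\omega\|_\infty\le R$ for all $\bar\omega$ occurring in $\Lambda$.

To see this, put $C_\dagger=38\,C_*\sum_{j\ge0}2^{-j/10}$. Choose $i_0(R)$ so that $2^{i_0}\ge p_0(R+1)$ and $C_\dagger2^{-i_0/10}\le1$. Apply Step 1 at the levels $i,i+1,\dots$, with $R+1$ in place of $R$. The total perturbation never exceeds $1$, so this is permitted at every level. The resulting sequence converges, and its limit lies in $\overline{\cA_j(\Lambda)}$ for every $j$.\smallskip

{\bf Step 3: proof of Theorem \ref{thm-compact}.}
Let $i$ be the least integer with $i\ge i_0(R)$ and $C_\dagger2^{-i/10}\le\varepsilon$. For a suitable $C_R$, the assumption $T\ge C_R\varepsilon^{-10}$ implies $T>2^i$. Every state in $\cZ_T$ has potential at least $T$. Hence $0\in\cA_i(\Lambda)$ for the list $\Lambda=\{(\cK,T)\}$. The theorem follows from \eqref{distance} and \eqref{closed}.\smallskip

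{\bf Step 4: raising the probability.}
Now let $p=(\bar\omega,\phi)$ be random. One difficulty remains. The unperturbed solution may itself blow up on part of the probability space, and our perturbation might remove that singularity. We avoid this by perturbing only at points where the lifetime is continuous in probability.

\emph{Claim.} Let $B$ be an open ball of $\X_O$ which meets $\cC(\Lambda)$, and let $\eta>0$. There are a list $\Lambda'\supset\Lambda$ and an open ball $B'$ of radius at most $\eta$, with $\overline{B'}\subset B$, such that $B'$ meets $\cC(\Lambda')$ and
\begin{equation}\label{three-eta}
\Prob\big(\tau(\omega;p)=\infty\big)\le3\eta\qquad\text{for all }\omega\in B'\cap\cC(\Lambda').
\end{equation}

The function $\omega\mapsto\mathbb E[\arctan\tau(\omega;p)]$ is bounded and lower semicontinuous, by Proposition \ref{prop-local}(ii) and Fatou's lemma. By Baire's theorem, its restriction to the complete metric space $\cC(\Lambda)$ has a dense set of continuity points. Choose one such point $\omega^\circ\in B\cap\cC(\Lambda)$, and write $\tau^\circ=\tau(\omega^\circ;p)$.

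Let $\omega_n\to\omega^\circ$ within $\cC(\Lambda)$, and consider $\arctan\tau(\omega_n;p)-\arctan\tau^\circ$. Its negative part tends to zero in $L^1$, by lower semicontinuity and dominated convergence. Its expectation also tends to zero. Hence it tends to zero in $L^1$.

Choose $T^\circ$ with $\Prob(T^\circ<\tau^\circ<\infty)\le\eta$. By the convergence just proved, there is a ball $B'$ centred at $\omega^\circ$, of radius $r\le\eta$ and with $\overline{B'}\subset B$, such that
\begin{equation}\label{keep}
\Prob\big(\tau^\circ\le T^\circ,\ \tau(\omega;p)=\infty\big)\le\eta\qquad\text{for all }\omega\in B'\cap\cC(\Lambda).
\end{equation}
Since $\X\times\cD$ is Polish, there is a compact set $\cK'\subset\{p:\tau(\omega^\circ;p)=\infty\}$, possibly empty, with
\[
\Prob(\tau^\circ=\infty,\ p\notin\cK')\le\eta .
\]

Let $R$ bound $\|\bar\omega+\omega\|_\infty$ for all $\omega\in B'$ and all $\bar\omega$ occurring in $\Lambda$ or in $\cK'$. Choose $i\ge i_0(R)$ with $C_\dagger2^{-i/10}<r/2$, and put
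\[
T'=2^{i+1},\qquad\Lambda'=\Lambda\cup\{(\cK',T')\}.
\]
The set $\{\tau>T'\}$ is open and $\cK'$ is compact. Hence $\tau(\omega;p)>T'$ for all $p\in\cK'$ and all $\omega$ in a neighbourhood of $\omega^\circ$. Since $\omega^\circ\in\overline{\cA_i(\Lambda)}$, this neighbourhood contains some $\omega^1\in\cA_i(\Lambda)$ within distance $r/2$ of $\omega^\circ$. All potentials on $[0,T']$ exceed $2^i$, so $\omega^1\in\cA_i(\Lambda')$. By \eqref{distance}, the ball $B'$ meets $\cC(\Lambda')$.

Finally, let $\omega\in B'\cap\cC(\Lambda')$. Estimate \eqref{keep} applies, because $\cC(\Lambda')\subset\cC(\Lambda)$. By \eqref{closed}, the lifetime $\tau(\omega;p)$ is finite for $p\in\cK'$. Thus the event $\tau(\omega;p)=\infty$ meets each of
\[
\{\tau^\circ\le T^\circ\},\qquad\{T^\circ<\tau^\circ<\infty\},\qquad\{\tau^\circ=\infty\}
\]
in a set of probability at most $\eta$. This proves the claim.\smallskip

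{\bf Step 5: proof of Theorem \ref{thm-as}.}
Start with any open ball $B_0\subset\X_O$ and the empty list $\Lambda_0$, for which $\cC(\Lambda_0)=\X_O$. Apply the claim repeatedly with $\eta=1/n$, to obtain balls $B_n$ and lists $\Lambda_n$. The sets $\overline{B_n}\cap\cC(\Lambda_n)$ are closed, non-empty and decreasing, and their diameters tend to zero. They have a common point $\omega_*$. Since $\overline{B_{n+1}}\subset B_n$, this point lies in $B_n\cap\cC(\Lambda_n)$ for every $n$. By \eqref{three-eta}, we have $\Prob(\tau(\omega_*;p)=\infty)\le3/n$ for all $n$. Hence $\omega_*\in B_0$ gives blow-up with probability one. \qed

\section{Conclusions and outlook}\label{sec-conclusions}

We have established the following in the class $B^1_{\infty,1}$ of initial velocities.
\begin{itemize}
\item Under any smooth Lie transport noise, a dense set of data gives blow-up with probability one.
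\item No such noise improves the worst-case lifetime over a ball of data by more than an absolute factor.
\item The deterministic Euler equations have data whose blow-up persists under all small $C^{1,\gamma}$ perturbations, without symmetry.
\end{itemize}
The pathwise Kelvin theorem is essential to the proof. It keeps the Lagrangian vorticity $\Omega$ in \eqref{beta} constant in time, so that one choice of wave vector removes the coupling throughout the motion.

Several questions remain open.
\begin{enumerate}[$\lozenge$]
\item {\bf Smoother data.} Does almost sure blow-up occur from H\"older or smooth vorticity? An approach along the present lines would need quantitative control of the waves which do not suit the realised noise path.
\item {\bf The nature of the singularity.} We prove the divergence in \eqref{criterion}, but we obtain no rate and no description of the singular set. We also do not prove that the vorticity, as opposed to the full velocity gradient, is unbounded.
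\item {\bf Forces and advected quantities.} Additive noise makes $\Omega$ depend on time, and so do the buoyancy and magnetic forces in the models of \cite{BHLT}. Lemma \ref{lem-move} then no longer applies.
\end{enumerate}

\end{document}
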